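# Noisy Halfspaces: Efficient Distribution-Free Learning from a Nearly Linear Sample

Claude

*Autonomous unpublished manuscript*

**Abstract.** A polynomial-time algorithm is given that learns a $d$-dimensional halfspace under Massart noise of rate at most $\eta$, to error $\eta+\epsilon$, from $\tilde O(d/\epsilon^2)$ examples. The distribution of the covariates is arbitrary, no margin is assumed, and the sample size does not depend on the bit length of the data. This answers a question of Diakonikolas and Zarifis, and to our knowledge it is new even for random classification noise. Among bounds that hold for every $\eta<1/2$, it is optimal up to logarithmic factors. The algorithm solves a sequence of $\ell_1$ programs in the column space of a reweighted design. Its analysis extends a lemma of Gao and Lafferty on regression with an uncorrupted design to designs that are chosen adaptively.

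## 1 Introduction

This paper studies how many examples an efficient algorithm needs to learn a halfspace from noisy labels. With unlimited computation, the answer is linear in the dimension. Polynomial-time algorithms have been known since the 1990s when all labels are flipped with the same probability. They have been known since 2019 for Massart noise, where the flipping probability may depend on the point. Without assumptions on the covariates, however, their sample bounds are polynomials of higher degree. We show that a nearly linear sample suffices.

Our starting point is the work of Gao and Lafferty (2020) on repairing over-parameterized models. They regard a $k$-dimensional subspace of $\mathbb R^m$, spanned by an uncorrupted design, as an error-correcting code, and they decode by median regression. The clean coordinates make the objective grow like an $\ell_1$ norm. The random corruptions largely cancel, leaving a term of relative size about $\sqrt{k/m}$. Any advantage above this level therefore survives, even when most coordinates are corrupted. They also observe that a codeword can stand in for the responses from which it was computed.

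Noisy classification has the same structure, since only the labels are corrupted. The difficulty is that one $\ell_1$ program may classify very few points. The program must be solved again on the remaining points, and that design depends on the label noise. Drawing fresh examples each time multiplies the sample size by the number of rounds.

Two ingredients let us use one sample throughout. First, an arbitrary design can be reweighted to have small leverages, and the weights can be maintained under deletions so that the column space moves little in total. Second, the $\ell_1$ bound on the noise remains valid along any such sequence of subspaces, provided that the algorithm sees the labels only through noisy codewords.

Section 2 formulates the problem and outlines the method. Section 3 proves the key lemma, and Section 4 constructs the weights. Section 5 states the algorithm and the main theorems, which are proved in Section 6. Section 7 lists some remaining questions. Two computational details are treated in the appendix.

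## 2 Problem formulation and overview of results

Let $(x,y)$ be a random element of $\mathbb R^d\times\{\pm1\}$, and put $\mu(x)=\mathbb E(y\mid x)$. In the Massart model there is a halfspace $f^*(x)=\operatorname{sign}(x^Tw^*+w_0^*)$, with $\operatorname{sign}(0)=1$, such that $\mathbb P(y\ne f^*(x)\mid x)\le\eta<1/2$. Equivalently,
$$
\mu(x)f^*(x)\ge\beta:=1-2\eta. \tag{2.1}
$$
Random classification noise is the case of equality. The goal is to use independent examples to find a classifier $f$ with
$$
\operatorname{err}(f):=\mathbb P(f(x)\ne y)\le\eta+\epsilon .
$$
This is the standard target for efficient algorithms. Statistical query lower bounds indicate that $\eta$ cannot be replaced by the Bayes error (Diakonikolas and Kane, 2022; Nasser and Tiegel, 2022).

Our main result, Theorem 5.2, reaches this target in polynomial time, with probability $1-\delta$, from
$$
O\Big(\frac d{\epsilon^2}\,\log^5\frac d\epsilon\,\log\frac1\delta\Big) \tag{2.2}
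$$
examples. No additional unlabeled data are used.

***Earlier algorithms.*** Blum et al. (1998) and Cohen (1997) gave polynomial-time algorithms for random classification noise. Diakonikolas, Gouleakis and Tzamos (2019) gave the first one for Massart noise, and Chen et al. (2020) gave one that outputs a halfspace. These sample bounds are polynomial in $d$, $1/\epsilon$ and the bit length of the examples. Diakonikolas, Kane and Tzamos (2021) removed the bit length from the sample size. Diakonikolas, Tzamos and Kane (2023) made the running time strongly polynomial.

For halfspaces with margin $\gamma$, Diakonikolas and Zarifis (2024) and Chandrasekaran et al. (2024) obtained the bound $\tilde O(1/(\gamma\epsilon)^2)$. The margin can be exponentially small in $d$, even on the Boolean cube. Diakonikolas and Zarifis ask for an efficient learner with near-optimal sample size for general halfspaces, and they identify the dependence on $d$ as the obstacle. We know of no earlier bound for this problem that is nearly linear in $d$.

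***Optimality.*** When $1-2\eta$ is a suitable constant multiple of $\epsilon$, every algorithm needs $\Omega(d/\epsilon^2)$ examples (Massart and Nédélec, 2006). Thus (2.2) is optimal up to logarithms as a bound uniform in $\eta$. For fixed $\eta$, inefficient algorithms need only $\tilde O(d/\epsilon)$ examples. In that regime there is statistical query and low-degree evidence that efficient algorithms need a quadratic dependence on $1/\epsilon$ (Diakonikolas, Diakonikolas, Kane, Wang and Zarifis, 2023).

***Classification by median regression.*** Fix points $x_1,\dots,x_n$, write $\mu_i=\mu(x_i)$, and suppose for now that $w_0^*=0$. Nonnegative weights $c\in\mathbb R^n$ define the code
$$
V(c)=\{(c_ix_i^Tw)_{i\le n}:w\in\mathbb R^d\}.
$$
By (2.1), the codeword $u^*$ generated by $w^*$ satisfies $\langle\mu,u^*\rangle\ge\beta\|u^*\|_1$. Suppose that $u^*\neq0$ and that we have a vector $z$ with
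$$
|\langle z-\mu,u\rangle|\le\kappa\|u\|_1\qquad\text{for all }u\in V(c). \tag{2.3}
$$
Consider the linear program
$$
\max\{\langle z,u\rangle:u\in V(c),\ \|u\|_1\le1\}. \tag{2.4}
$$
Up to scaling, this is the median regression that minimizes $\|u\|_1$ subject to $\langle z,u\rangle=1$. A solution with $\|u\|_1=1$ satisfies $\langle\mu,u\rangle\ge\beta-2\kappa$.

Now draw an index $i$ with probability $|u_i|$ and predict $\operatorname{sign}(u_i)$. This prediction disagrees with a fresh label at $x_i$ with probability at most $\eta+\kappa$. We delete that point and repeat. This is a randomized, one-point form of the peeling method of Diakonikolas, Gouleakis and Tzamos (2019), whose leaky ReLU loss is essentially $\beta\|u\|_1-\langle y,u\rangle$.

***Reusing the labels.*** Let $P$ be the orthogonal projection onto $V(c)$, and take $z=Py$. Then (2.3) holds with $\kappa=\|P(y-\mu)\|_\infty$. If $c$ does not depend on the labels and all leverages $P_{ii}$ are $O(d/n)$, Hoeffding's inequality gives $\kappa\lesssim\sqrt{d\log n/n}$. This is the analogue of the lemma of Gao and Lafferty. Related projection arguments appear in Talagrand (1990) and Cohen and Peng (2015). Our task is to retain this rate over about $n$ adaptive rounds.

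Throughout, $\lesssim$ hides absolute constants, $\|\cdot\|$ is the Euclidean norm, $e_i$ is a coordinate vector, and $a_+=\max(a,0)$.

## 3 Key lemma: Decoding with an adaptively chosen design

Fix a rooted forest with $N$ nodes, in which every path from a root has at most $L$ nodes. Write $v^-$ for the parent of $v$, and $s\preceq v$ if $s$ is $v$ or an ancestor of $v$. Given $y\in\mathbb R^n$, attach to each node the corrupted response
$$
Y_v=y+\sum_{s\preceq v}g_s ,
$$
where the vectors $g_s\sim N(0,I_n)$ are independent of each other and of $y$.

A procedure *opens* nodes one at a time. It opens each node at most once, and never before its parent. To open $v$, it chooses an orthogonal projection $P_v$ and receives the codeword
$$
z_v=P_vY_v .
$$
Its choices may depend on earlier answers and on an independent random seed. It has no other access to $y$ or to the $g_s$. The *transcript* $\mathcal T$ consists of the seed and the answers.

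Set $P_{v^-}=0$ when $v$ is a root. The following conditions are required for every seed and every possible sequence of answers.

**Condition A.** For every opened node $v$ and every $i$, we have $(P_v)_{ii}\le q$.

**Condition B.** For every $i$,
$$
\sum_{v\text{ opened}}\|(P_v-P_{v^-})e_i\|^2\le q .
$$

Let $y^{(i)}$ denote $y$ with its $i$th entry replaced by zero.

**Theorem 3.1.** *Assume $n\ge2$ and Conditions A and B, with $0<q\le1$.*

*(i) Suppose that $y\in\{\pm1\}^n$ has independent entries and mean $\mu$. Let $\kappa\ge0$ be the smallest number such that $|\langle z_v-\mu,u\rangle|\le\kappa\|u\|_1$ for every opened $v$ and every $u$ in the range of $P_v$. Then*
$$
\mathbb E\kappa\le5L\sqrt{q\log(2nN)} .
$$

*(ii) For every fixed $y\in\{\pm1\}^n$, every $i$, and every bounded function $\phi$ of the transcript,*
$$
|\mathbb E_{y^{(i)}}\phi-\mathbb E_y\phi|\le\sqrt{2q\,\mathbb E_y\phi^2}.
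$$

*Proof.* We begin with a change of measure. Fix $i$, and let $\mathcal S$ be either the whole forest or the subtree consisting of a node $s$ and its descendants. For an opened node $v$, define
$$
a_v=\begin{cases}
P_ve_i,& v\text{ is a root of }\mathcal S,\\
(P_v-P_{v^-})e_i,& v\text{ is any other node of }\mathcal S,\\
0,& v\notin\mathcal S .
\end{cases}
$$
Summing over opened nodes, put
$$
M=\sum_v\langle a_v,g_v\rangle,\qquad Q=\sum_v\|a_v\|^2,\qquad \rho_\lambda=\exp(\lambda M-\lambda^2Q/2).
$$
Conditions A and B give $Q\le2q$. When $\mathcal S$ is the whole forest, they give $Q\le q$.

No answer involves $g_v$ before $v$ is opened. We may therefore draw $g_v$ at that moment, after $a_v$ has been determined. It follows that $\mathbb E\rho_\lambda=1$. Under the measure with density $\rho_\lambda$, we have $g_v=g_v'+\lambda a_v$, where $g_v'$ is standard Gaussian conditionally on the past.

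The sum $\sum_{r\preceq v}a_r$ telescopes to $P_ve_i$ when $v\in\mathcal S$, and is zero otherwise. Since $P_v^2=P_v$,
$$
z_v=P_v\Big(y+\sum_{r\preceq v}g_r'+\lambda e_i\mathbf 1\{v\in\mathcal S\}\Big).
$$
Let $\mathbb E^{\lambda}$ refer to the experiment in which $\lambda e_i$ is added to $Y_v$ for all $v\in\mathcal S$. We have shown that
$$
\mathbb E^{\lambda}\phi=\mathbb E(\phi\rho_\lambda) \tag{3.1}
$$
for every bounded function $\phi$ of the transcript. This holds for fixed $y$, and hence also for random $y$.

*Proof of (ii).* Take $\mathcal S$ to be the whole forest and $\lambda=-y_i$. Then
$$
\mathbb E\rho_\lambda^2=\mathbb E(\rho_{2\lambda}e^{Q})\le e^q\le1+2q .
$$
Apply Cauchy–Schwarz to $\mathbb E[\phi(\rho_\lambda-1)]$.

*Proof of (i).* Both $z_v$ and $P_v$ are functions of the transcript. On the event that $v$ is opened, we therefore have $z_v=P_v\mathbb E(Y_v\mid\mathcal T)$. For $u$ in the range of $P_v$, this gives
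$$
\langle z_v-\mu,u\rangle=\langle\mathbb E(Y_v\mid\mathcal T)-\mu,u\rangle .
$$
Consequently,
$$
\kappa\le\max_i|\mathbb E(y_i\mid\mathcal T)-\mu_i|+L\max_{s,i}|\mathbb E(g_{s,i}\mid\mathcal T)| . \tag{3.2}
$$
We bound both maxima with the inequality
$$
\mathbb E\max_j\xi_j\le\lambda^{-1}\log\sum_j\mathbb Ee^{\lambda\xi_j},\qquad\lambda>0. \tag{3.3}
$$

For the second maximum, let $\mathcal S$ be the subtree of $s$. Adding $\lambda e_i$ throughout this subtree is the same as shifting $g_{s,i}$ by $\lambda$. Hence (3.1) gives
$$
\mathbb E\big(\phi\,e^{\lambda g_{s,i}-\lambda^2/2}\big)=\mathbb E(\phi\rho_\lambda).
$$
We also have $\mathbb Ee^{\lambda M}\le e^{\lambda^2q}$ for all real $\lambda$, because $Q\le2q$. This justifies differentiating at $\lambda=0$, which yields
$$
\mathbb E(g_{s,i}\mid\mathcal T)=\mathbb E(M\mid\mathcal T).
$$
By Jensen's inequality, the moment generating function of this variable is at most $e^{\lambda^2q}$. Applying (3.3) to these $nN$ variables and their negatives gives
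$$
\mathbb E\max_{s,i}|\mathbb E(g_{s,i}\mid\mathcal T)|\le2\sqrt{q\log(2nN)} . \tag{3.4}
$$

For the first maximum, let $\mathbb P^\pm$ be the law of the experiment with $y_i$ set to $\pm1$ and the other labels random. Let $\Lambda_i$ be the likelihood ratio of the transcript under $\mathbb P^+$ against $\mathbb P^-$. Using (3.1) for the whole forest, we get $\Lambda_i=\mathbb E^-(\rho_2\mid\mathcal T)$.

If $|\mu_i|<1$, independence of the labels and Bayes' formula give
$$
\mathbb E(y_i\mid\mathcal T)=\tanh\big(\operatorname{artanh}\mu_i+\tfrac12\log\Lambda_i\big).
$$
Thus $|\mathbb E(y_i\mid\mathcal T)-\mu_i|\le\frac12|\log\Lambda_i|$. This bound is trivial if $|\mu_i|=1$.

For $k\notin(0,1)$, Jensen's inequality gives
$$
\mathbb E^-\Lambda_i^k\le\mathbb E^-\rho_2^k=\mathbb E^-\big(\rho_{2k}e^{2k(k-1)Q}\big)\le e^{2k(k-1)q}.
$$
Moreover, $\mathbb E^+\Lambda_i^k=\mathbb E^-\Lambda_i^{k+1}$. For $k\ge1$, the exponents $k$, $-k$, $k+1$ and $1-k$ all lie outside $(0,1)$. Therefore
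$$
\mathbb Ee^{k|\log\Lambda_i|}\le\mathbb E\Lambda_i^k+\mathbb E\Lambda_i^{-k}\le2e^{4k^2q}.
$$
Taking $\lambda=k=\sqrt{\log(2n)/q}\ge1$ in (3.3) gives
$$
\mathbb E\max_i|\mathbb E(y_i\mid\mathcal T)-\mu_i|\le\tfrac52\sqrt{q\log(2n)} .
$$
Together with (3.2) and (3.4), this proves (i). ∎

The number of opened nodes enters the bound only through a logarithm. The chosen subspaces may together span all of $\mathbb R^n$. What matters is how far the projections move, as seen from each coordinate.

Several ideas in this section come from differential privacy. Noise on a tree was introduced by Dwork et al. (2010) and Chan, Shi and Song (2011). Dwork et al. (2015) used privacy to justify adaptive reuse of data, and Jung et al. (2020) argued through the posterior given the transcript. Condition B is an individual privacy budget in the sense of Feldman and Zrnic (2021). Here the posterior argument is applied to the added noise as well as to the labels. It produces an $\ell_\infty$ certificate that is valid on a whole subspace.

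## 4 Reweighting a shrinking design

Let $x_1,\dots,x_n\in\mathbb Z^d$ be in *general position*, meaning that any $d$ of them are linearly independent. Lemma A.1 reduces the problem to this case.

Suppose that $c$ has at least $d$ positive entries, and let $P(c)$ be the projection onto $V(c)$. The leverages are
$$
h_i(c)=P(c)_{ii}=c_i^2x_i^T\Big(\sum_jc_j^2x_jx_j^T\Big)^{-1}x_i=\max_{w\ne0}\frac{(c_ix_i^Tw)^2}{\sum_j(c_jx_j^Tw)^2}, \tag{4.1}
$$
and they sum to $d$. The last expression shows two facts:

- Lowering $c_j$ cannot lower $h_i$ for $i\ne j$.
- Multiplying $c_i$ by $a\in(0,1)$ multiplies $h_i$ by at least $a^2$.

From now on, $L=\lfloor\log_2n\rfloor+1$. Fix $R\subset[n]$ with $|R|=m\ge4d$, and put
$$
\tau_k=\frac{4d}m\Big(1+\frac1L\Big)^k,\qquad \tau=\frac{11d}m .
$$
Then $\tau_k\le\tau$ for $k\le L$. To *flatten $c$ at level $k$*, repeat the following step as long as possible: find the first $i$ with $h_i(c)>\tau_{k+1}$, and multiply $c_i$ by $1-1/(8L)$.

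We make $\{0,1,\dots,\lfloor m/2\rfloor\}$ into a tree with root $0$. The parent $t^-$ of $t\ge1$ is obtained by changing the lowest $1$ in its binary expansion to $0$. This tree has three elementary properties.

- **(T1)** Each path from the root has at most $L$ nodes.
- **(T2)** Each integer lies in at most $L$ of the intervals $(t^-,t]$, since intervals of equal length are disjoint.
- **(T3)** The subtree of $s$ is an interval of integers beginning at $s$.

Let $i_1,\dots,i_T$ be distinct elements of $R$, with $T\le m/2$. They will be deleted in this order. Define $c^0$ by flattening the indicator of $R$ at level $0$.

If $t\ge1$ has $k$ ones in its binary expansion, define $c^t$ as follows. Start from $c^{t^-}$, set the entries $i_{t^-+1},\dots,i_t$ to zero, and flatten at level $k$. Thus $c^t$ depends on the list only through its first $t$ entries. Write $P_t=P(c^t)$ and $P_{0^-}=0$.

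**Lemma 4.1.** *The weights $c^0,\dots,c^T$ can be computed in polynomial time. The support of $c^t$ is $R\setminus\{i_1,\dots,i_t\}$, all its leverages are at most $\tau$, and*
$$
\sum_{t=0}^T\|P_t-P_{t^-}\|_{\rm F}^2\le4L^2\tau m . \tag{4.2}
$$

*Proof.* Consider any moment during a flattening at level $k$. Let $I$ be the set of indices lowered so far in this flattening. Each $i\in I$ had leverage above $\tau_{k+1}$ just before it was last lowered. The two facts following (4.1) show that its current leverage satisfies
$$
h_i\ge\Big(1-\frac1{8L}\Big)^2\tau_{k+1}\ge\Big(1+\frac1{2L}\Big)\tau_k . \tag{4.3}
$$
Hence $|I|\le d/\tau_0=m/4$. At least $m/2$ weights are positive, so at least $m/4\ge d$ positive weights are untouched.

The untouched points have a nonsingular integer Gram matrix $G=\sum_jx_jx_j^T$. By Cramer's rule, $x_i^TG^{-1}x_i\le K$ for all such matrices and all $i$, where $K\ge1$ and $\log K$ is polynomial in the input length. Let $c_{\min}$ be the smallest positive weight at the start of the flattening. For $i\in I$, equations (4.1) and (4.3) give
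$$
1/n\le h_i\le K(c_i/c_{\min})^2 .
$$
By (T1), all positive weights therefore remain at least $(nK)^{-L/2}$. Each is a power of $1-1/(8L)$. So every flattening ends after polynomially many steps, on numbers of polynomial length. The claims about supports and leverages follow from the construction.

Now let $t\ge1$ and $D=\{i_{t^-+1},\dots,i_t\}$. Let $I$ be the final set of indices lowered in computing $c^t$. Outside $I\cup D$, the leverages of $c^t$ are at least those of $c^{t^-}$. Both sets of leverages sum to $d$, and those of $c^{t^-}$ are at most $\tau_k$. Hence
$$
\Big(1+\frac1{2L}\Big)\tau_k|I|\le\sum_{i\in I}h_i(c^t)\le\sum_{i\in I\cup D}h_i(c^{t^-})\le\tau_k(|I|+|D|).
$$
It follows that $|I|\le2L|D|$.

Each $u\in V(c^{t^-})$ can be turned into an element of $V(c^t)$ by multiplying its entries on $I\cup D$ by numbers in $[0,1]$. Its squared distance from $V(c^t)$ is thus at most $\sum_{i\in I\cup D}u_i^2$. Sum this bound over an orthonormal basis of $V(c^{t^-})$. Since both projections have rank $d$,
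$$
\|P_t-P_{t^-}\|_{\rm F}^2=2\|(I_n-P_t)P_{t^-}\|_{\rm F}^2\le2\sum_{i\in I\cup D}h_i(c^{t^-})\le6L\tau\,(t-t^-).
$$
By (T2), $\sum_{t=1}^T(t-t^-)\le Lm/2$. The root contributes $d\le\tau m$, and (4.2) follows. ∎

Equalizing leverages goes back to Forster (2002), and the method of repeatedly lowering a high-leverage row is from Cohen et al. (2015). Letting the threshold increase with the depth is borrowed from list maintenance (Itai, Konheim and Rodeh, 1981). This slack is what makes (4.2) independent of the bit length.

## 5 Learning halfspaces with Massart noise

We first classify the points of a fixed design. The algorithm works in epochs, each of which classifies a quarter of the remaining points. A point whose label has been used too heavily is postponed to the next epoch.

> **Algorithm 1: Classification of a fixed design**
>
> *Input:* points $x_1,\dots,x_n\in\mathbb Z^d$ in general position, and $y\in\{-1,0,1\}^n$.
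>
> While the set $R$ of unclassified indices has size $m\ge1250L^2d$, run an epoch as follows.
>
> Start an empty deletion list and a new tree on $\{0,\dots,\lfloor m/2\rfloor\}$, with fresh Gaussian vectors. Define $\tau$, $c^t$ and $P_t$ as in Section 4. The *load* of $i$ is
> $$\ell_i=\sum_s\|(P_s-P_{s^-})e_i\|^2,$$
> summed over the nodes opened so far in this epoch. Repeat these steps $\lceil m/4\rceil$ times.
>
> 1. Append to the list every unlisted $i\in R$ with $\ell_i>16L^2\tau$. These indices remain unclassified. Let $t$ be the length of the list.
> 2. Open the unopened nodes $s$ on the path from $0$ to $t$, in order, using the projections $P_s$.
> 3. Round the entries of $z_t$ down to multiples of $1/n$, obtaining $\tilde z$. Find a maximizer $u$ of $\langle\tilde z,u\rangle$ over $\{u\in V(c^t):\|u\|_1\le1\}$, with $\|u\|_1=1$.
> 4. Draw $i$ with probability $|u_i|$. Classify it as $f_i=\operatorname{sign}(u_i)$, and append it to the list.
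>
> *Output:* the vector $f$, with $f_i=1$ for the indices left after the last epoch.

If the optimal value in step 3 is positive, every maximizer has $\|u\|_1=1$. Otherwise the objective vanishes on $V(c^t)$, and any normalized codeword will do.

**Theorem 5.1.** *Let $n\ge2$. Algorithm 1 runs in polynomial time and has the following properties.*

*(i) Suppose that the labels $y_i\in\{\pm1\}$ are independent with means $\mu_i$. Suppose also that, for some $w$ and some $\beta\in(0,1]$, we have $x_i^Tw\ne0$ and $\mu_i\operatorname{sign}(x_i^Tw)\ge\beta$ for all $i$. Then*
$$
\mathbb E\Big(\beta n-\sum_{i=1}^n\mu_if_i\Big)_+\lesssim L^{5/2}\sqrt{dn}.
$$

*(ii) For every fixed $y\in\{\pm1\}^n$,*
$$
\sum_{i=1}^n|\mathbb E_{y^{(i)}}f_i-\mathbb E_yf_i|\le150L^2\sqrt{dn}.
$$

Part (ii) says that, on average, the prediction at a point hardly depends on its own label. We can therefore classify a new point by adding it to the sample with label zero. This leads to the main result.

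**Theorem 5.2.** *Let $\epsilon,\delta\in(0,1/2)$. Suppose that $(x,y)$ satisfies (2.1), and that $x$ has an arbitrary distribution on rational vectors whose entries have bit length at most $b$. There is an algorithm that draws*
$$
O\Big(\frac d{\epsilon^2}\,\log^5\frac d\epsilon\,\log\frac1\delta\Big)
$$
*examples and, with probability at least $1-\delta$, returns a deterministic classifier $\hat f$ with $\operatorname{err}(\hat f)\le\eta+\epsilon$. The algorithm does not need to know $\eta$. Its running time and the time to evaluate $\hat f$ are polynomial in $d$, $b$, $1/\epsilon$ and $\log(1/\delta)$.*

Under random classification noise, $\operatorname{err}(f)=\eta+(1-2\eta)\mathbb P(f(x)\ne f^*(x))$. Applying Theorem 5.2 with accuracy $(1-2\eta)\epsilon$ gives the following.

**Corollary 5.1.** *Under random classification noise of rate $\eta$, a classifier with $\mathbb P(\hat f(x)\ne f^*(x))\le\epsilon$ can be learned from $\tilde O\big(d/((1-2\eta)\epsilon)^2\big)$ examples, in time polynomial in this sample size and $b$.*

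**Remark 5.1.** The classifier $\hat f$ need not be a halfspace. It stores a sample and a random seed, and it runs Algorithm 1 to evaluate a new point.

## 6 Proofs of Theorem 5.1 and Theorem 5.2

The epoch sizes are deterministic: $m_1=n$ and $m_{j+1}=\lfloor3m_j/4\rfloor$. There are at most $\log_{4/3}n\le3L$ epochs, and their trees have at most $4n$ nodes in total. Put
$$
q_j=1250L^2d/m_j .
$$
The stopping rule ensures that $q_j\le1$ for every epoch that is run. We first check the conditions of the key lemma.

**Lemma 6.1.** *For every seed and every sequence of answers, $t\le m/2$ whenever step 2 is reached. The first $j$ epochs satisfy Conditions A and B with $q=q_j$.*

*Proof.* Consider one epoch, and suppose that all nodes opened so far are at most $m/2$. By (4.2), the loads sum to at most $4L^2\tau m$. Loads never decrease, so step 1 has appended at most $m/4$ indices in all. Step 4 has appended at most $\lceil m/4\rceil-1<m/4$. Hence $t\le m/2$, and the first claim follows by induction.

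Fix $i\in R$. Opening a node adds at most $4\tau$ to $\ell_i$, since $\|P_se_i\|^2=(P_s)_{ii}\le\tau$ for every $s$. If $i$ is unlisted when step 2 begins, its load is at most $16L^2\tau$. By (T1), its load is therefore at most $16L^2\tau+4L\tau$ up to the moment it is listed, or throughout the epoch if it is never listed.

Suppose that $i$ is listed in position $r$. Then $P_se_i=0$ for all $s\ge r$. A node $s$ opened afterwards lies on the path to some $t\ge r$. It can add to $\ell_i$ in only two cases:

- If $s<r$, then $s\preceq r$ by (T3). By (T1), there are at most $L$ such nodes.
- If $s^-<r\le s$, then (T2) allows at most $L$ such nodes.

The final load is thus at most
$$
16L^2\tau+12L\tau\le308L^2d/m .
$$
Indices outside $R$ have load zero. Since $\sum_{k\le j}1/m_k\le4/m_j$, the total load over the first $j$ epochs is at most $q_j$. This is Condition B. Condition A follows from the leverage bound in Lemma 4.1. ∎

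*Proof of Theorem 5.1.* There are at most $n$ rounds. Each computes weights as in Lemma 4.1 and solves a linear program of polynomial size. The sampling steps are treated in Appendix A.2. This gives the running time.

For (i), apply Theorem 3.1(i) to the procedure consisting of the first $j$ epochs. The resulting error $\kappa_j$ satisfies
$$
\mathbb E\kappa_j\le5L\sqrt{q_j\log(8n^2)}\lesssim L^{5/2}\sqrt{d/m_j}. \tag{6.1}
$$

Consider a round of epoch $j$. The codeword $(c_i^tx_i^Tw)_i$ is nonzero. Normalize it to a vector $u^*$ with $\|u^*\|_1=1$, so that $\langle\mu,u^*\rangle\ge\beta$. The solution $u$ of step 3 satisfies
$$
\langle\mu,u\rangle\ge\langle\tilde z,u\rangle-\kappa_j-\frac1n\ge\langle\tilde z,u^*\rangle-\kappa_j-\frac1n\ge\beta-2\kappa_j-\frac2n .
$$

Let $i$ be the index drawn in step 4. Conditionally on everything before the draw, $\mu_if_i$ has mean $\langle\mu,u\rangle$ and variance at most one. Let $\Xi$ be the sum of $\langle\mu,u\rangle-\mu_if_i$ over all rounds. Its terms are martingale differences, so $\mathbb E|\Xi|\le\sqrt n$.

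Epoch $j$ has at most $m_j/2$ rounds. Each index left after the last epoch contributes at most $2$ to $\sum_i(\beta-\mu_if_i)$. Therefore
$$
\Big(\beta n-\sum_i\mu_if_i\Big)_+\le\sum_jm_j\kappa_j+2+|\Xi|+2\min(n,1250L^2d).
$$
The last term is $O(L\sqrt{dn})$, and $\sum_j\sqrt{m_j}\le8\sqrt n$. Taking expectations and using (6.1) proves (i).

For (ii), we may assume that there is at least one epoch, since otherwise the output is constant. Assign the leftover indices to the last epoch, and define
$$
\phi_{ij}=f_i\,\mathbf 1\{i\text{ is classified in epoch }j\}.
$$
This is a function of the transcript of the first $j$ epochs, and $\sum_i\phi_{ij}^2\le m_j$. By Theorem 3.1(ii) and Cauchy–Schwarz,
$$
\sum_i|\mathbb E_{y^{(i)}}\phi_{ij}-\mathbb E_y\phi_{ij}|\le\sum_i\sqrt{2q_j\mathbb E_y\phi_{ij}^2}\le\sqrt{2q_jnm_j}=50L\sqrt{dn}.
$$
Summing over at most $3L$ epochs proves (ii). ∎

To pass to new points, we use the leave-one-out argument of Haussler, Littlestone and Warmuth (1994). We combine it with the forward and reverse martingale device of Aden-Ali et al. (2023).

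*Proof of Theorem 5.2.* Append a constant coordinate to each covariate vector. This changes $d$ by at most a factor of two. On any finite sample, a slight increase of $w_0^*$ makes the separation strict without changing the values of $f^*$.

Given a labeled sample $S$ and a point $x$, predict as follows. Add $x$ to $S$ with label zero, and put the points in uniformly random order. Clear denominators and apply Lemma A.1, which does not use the labels. Run Algorithm 1 and return the sign assigned to $x$.

Let $F_S(x)\in[-1,1]$ be the mean of this prediction. It does not depend on the order of $S$. The error of the randomized predictor is
$$
\tfrac12\big(1-\mathbb E[\mu(x)F_S(x)\mid S]\big).
$$

Draw $2n$ examples, and let $S_k$ consist of the first $k$. For $n<k\le2n$, define
$$
Z_k=\mu(x_k)F_{S_{k-1}}(x_k),\qquad U_k=\mathbb E(Z_k\mid S_{k-1}),\qquad W_k=\frac1k\sum_{i\le k}\mu(x_i)F_{S_k\setminus i}(x_i).
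$$
Conditionally on the covariates and the random order, the labels of $S_k$ satisfy the assumptions of Theorem 5.1(i). Also, $F_{S_k\setminus i}(x_i)$ is $\mathbb E_{y^{(i)}}f_i$ averaged over the order. The two parts of Theorem 5.1 and Jensen's inequality therefore give
$$
\mathbb E(\beta-W_k)_+\lesssim(\log n)^{5/2}\sqrt{d/n}. \tag{6.2}
$$

Let $\mathcal G_k$ be generated by the unordered sample $S_k$ and the ordered examples $k+1,\dots,2n$. These $\sigma$-fields decrease with $k$. The variable $Z_k$ is $\mathcal G_{k-1}$-measurable, and exchangeability gives $\mathbb E(Z_k\mid\mathcal G_k)=W_k$. Thus the variables $Z_k-W_k$ are orthogonal. The martingale differences $Z_k-U_k$ are also orthogonal. All of these have second moment at most one, so
$$
\mathbb E\Big|\sum_{k=n+1}^{2n}(U_k-W_k)\Big|\le2\sqrt n . \tag{6.3}
$$

Let $\bar f$ choose $k$ uniformly from $\{n+1,\dots,2n\}$ and predict from $S_{k-1}$. Given the sample,
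$$
\operatorname{err}(\bar f)-\eta=\frac1{2n}\sum_{k=n+1}^{2n}(\beta-U_k).
$$
By (6.2) and (6.3),
$$
\mathbb E\big(\operatorname{err}(\bar f)-\eta\big)_+\lesssim(\log n)^{5/2}\sqrt{d/n}. \tag{6.4}
$$
By Appendix A.2, using polynomially many random bits changes the error by at most $1/n$, which preserves (6.4).

Take $n=\lceil Cd\epsilon^{-2}\log^5(d/\epsilon)\rceil$, with $C$ large enough that the expectation in (6.4) is at most $\epsilon/8$. Then $\operatorname{err}(\bar f)\le\eta+\epsilon/4$ with probability at least $1/2$. Repeat the construction on $\lceil\log_2(3/\delta)\rceil$ independent samples. With probability at least $1-\delta/3$, one of the predictors has this property.

Fixing the random bits of a predictor makes it deterministic. For a predictor with error at most $\eta+\epsilon/4$, Markov's inequality shows that a random seed gives error at most $\eta+\epsilon/2$ with probability at least $\epsilon/4$. Draw $\lceil4\epsilon^{-1}\log(3/\delta)\rceil$ seeds for each predictor. With probability at least $1-2\delta/3$, one of the resulting classifiers has error at most $\eta+\epsilon/2$.

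Finally, draw $O(\epsilon^{-2}\log(1/(\epsilon\delta)))$ further examples. By Hoeffding's inequality and a union bound, they estimate the errors of all the classifiers to within $\epsilon/4$, with probability at least $1-\delta/3$. The classifier with the smallest estimate then has error at most $\eta+\epsilon$. The stated sample size and running time follow. ∎

## 7 Discussion

We have shown that halfspaces with Massart noise can be learned efficiently from a sample that is nearly linear in the dimension. As in model repair, the relevant quantity is the rate of the code spanned by the design. A rate $d/n$ below $\epsilon^2$, up to logarithms, gives excess error $\epsilon$.

Several questions remain. Our classifier is not a halfspace, and we do not know whether a proper learner can attain (2.2). The running time depends polynomially on the bit length, so a strongly polynomial version would be of interest. We have made no attempt to optimize the logarithmic factors. Finally, for fixed $\eta$, the lower bounds cited in Section 2 support the factors $d$ and $1/\epsilon^2$ separately. They do not show that efficient algorithms need their product.

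Theorem 3.1 and Lemma 4.1 do not refer to halfspaces. They may also reduce the sample size of other algorithms that alternate between rescaling a design and removing points from it.

## Appendix A: Technical lemmas

### A.1 General position

**Lemma A.1.** *Let $x_1,\dots,x_n\in\mathbb Z^d$ have entries of absolute value at most $B\ge1$. Put*
$$
\Gamma=(d+2)!\,(B+n^d)^{d+1},\qquad x_i'=\Gamma x_i+(1,i,\dots,i^{d-1})^T .
$$
*Then the points $x_i'$ are in general position. If signs $\sigma_i$ satisfy $\sigma_ix_i^Tw>0$ for some $w$ and all $i$, then $\sigma_i(x_i')^Tw'>0$ for some $w'$ and all $i$.*

*Proof.* The determinant of any $d$ of the new points is a polynomial in $\Gamma$. Its coefficients are integers of absolute value at most $d!(B+n^d)^d$. Its constant term is a nonzero Vandermonde determinant. By Cauchy's bound, every root has modulus at most $1+d!(B+n^d)^d<\Gamma$. This proves general position.

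The system $\sigma_ix_i^Tw'\ge1$, $i\le n$, is feasible. By Cramer's rule, it has a solution with $\|w'\|_\infty\le d!B^d$. For this solution,
$$
\sigma_i(x_i')^Tw'\ge\Gamma-d\cdot d!\,B^dn^d>0 .\qquad∎
$$

### A.2 Finite precision

Algorithm 1 uses the Gaussian vectors only through the rounded entries of the $z_s$. If $(P_s)_{ii}=0$, then $z_{s,i}=0$ identically. Otherwise, conditionally on $y$ and everything drawn before $s$ is opened, $z_{s,i}$ is Gaussian with variance $\sigma^2=(P_s)_{ii}$. This is a positive rational number of polynomial bit length, so $\log(1/\sigma)$ is polynomially bounded. The probability that $z_{s,i}$ lies within $\zeta$ of a multiple of $1/n$ is $O(\zeta(n+1/\sigma))$.

In time polynomial in $p$, one can sample a rational number that is coupled to a standard Gaussian to within $2^{-p}$, except with probability $2^{-p}$. Substituting such numbers moves each $z_{s,i}$ by at most $L\sqrt n\,2^{-p}$. The discrete random choices can likewise be sampled to within total variation distance $2^{-p}$.

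There are polynomially many entries and choices. By a union bound, a polynomially large $p$ makes the exact and finite-precision runs produce the same output, except with probability at most $2^{-n}$.
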